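\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MTA}{Theorem A}
\newtheorem*{MTB}{Theorem B}
\newtheorem*{MTC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{The structure, dimension and measure of the cut locus\\
in a Finsler manifold of arbitrary dimension
\footnote{Mathematics Subject Classification (2020): 53C22, 53C60, 28A78.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a structure theorem for the cut locus of a point or a compact submanifold in an $n$-dimensional Finsler manifold of class $C^s$, $s>2$. A cut locus of topological dimension $k$ is a $k$-dimensional submanifold outside a closed set, whose Hausdorff dimension we bound optimally for all $n$, $k$ and $s$. If $s>n-k+2$, in particular for smooth metrics, the $k$-dimensional Hausdorff measure of the cut locus is locally finite. We also determine all numbers which occur as Hausdorff dimensions of cut loci. They are all integers if and only if $s\ge n+1$. The extremal examples are Riemannian spheres close to the round one.
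\end{abstract}

\section{Introduction}

A wave front leaves a set $N$ and moves with a speed which depends on the position and the direction. The points where it collides with itself or comes to a focus for the first time form the cut locus of $N$ for a Finsler metric. This paper is about the following question.
\medskip\\
{\it What does the cut locus look like in a manifold of any dimension, and how smooth must the metric be to keep it from being a fractal?}
\medskip

On surfaces the picture is well understood. Hebda (\cite{H2}) and Itoh (\cite{I}) showed that the cut locus of a point on a smooth Riemannian surface has locally finite length. Tanaka and Sabau (\cite{TS}) showed that the cut locus of any closed subset of a Finsler surface is a local tree with rectifiable arcs. They point out that a structure theorem is missing in higher dimensions, name fractal behavior as the main obstacle, and record the conjecture that non-integer dimensions occur for metrics of low differentiability.

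In higher dimensions, the cut locus is triangulable for analytic metrics (\cite{B1}), but not always for smooth ones (\cite{GS}). For smooth Riemannian metrics, Itoh and Tanaka (\cite{IT1}) proved that its Hausdorff dimension is an integer. Its local homology was studied in \cite{H1}. For smooth metrics on $n$-manifolds it is also known that the cut locus is a hypersurface outside a set of dimension at most $n-2$ (\cite{BL}, \cite{IT1}, \cite{MM}), and that its $(n-1)$-dimensional measure is locally finite (\cite{IT2}, \cite{LN}, \cite{CR}). Angulo Ardoy and Guijarro (\cite{AG}) classified its points up to codimension three. The hypersurface theorem and the measure bound say nothing about a cut locus of dimension less than $n-1$, such as that of a simply connected compact symmetric space.

For finite differentiability, coverings by countably many hypersurfaces are studied in \cite{MM} and \cite{Me}; see \cite{MT} for the singular set of the distance from an arbitrary closed set. Fractal cut loci do exist: for each integer $l\ge2$, Itoh and Sabau (\cite{IS}) constructed one for a $C^l$ metric on a sphere whose dimension grows like $3^l$. We will see that the least possible dimension of such a sphere is exactly $l$.

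A map is said to be of class $C^s$, for a real number $s>0$, if its derivatives of order $l=\lceil s\rceil-1$ are locally H\"older continuous with exponent $s-l$. For an integer $s$ this is the class $C^{s-1,1}$. Our examples belong to the classical class $C^s$ in that case, so the results hold with either convention.

Throughout the paper $s>2$, and $(M,F)$ is a connected forward complete Finsler manifold of dimension $n\ge2$, with $F$ of class $C^s$ off the zero section. The set $N$ is a compact $C^s$ submanifold without boundary of dimension less than $n$, for example a point, and $C_N$ is its cut locus. For $1\le k\le n-1$ we put
\begin{equation}\label{Delta}
\Delta(k):=k-1+\min\Bigl\{\frac{n-k}{s-2},\ \frac{n-k+1}{s-1}\Bigr\}.
\end{equation}
The second fraction realizes the minimum when $s\le n-k+2$. The function $\Delta$ is strictly increasing, $\Delta(n-1)<n$, and $\Delta(k)-k$ has the sign of $n-k+2-s$.

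Our first theorem describes the structure of the cut locus.

\begin{MTA}
Let $U\subset M$ be an open set which meets $C_N$, and let $k$ be the topological dimension of $C_N\cap U$. If $k=0$, then $C_N\cap U$ is discrete. If $k\ge1$, then there is a relatively closed subset $Y$ of $C_N\cap U$ such that
\begin{enumerate}
\item $(C_N\cap U)\setminus Y$ is an embedded $k$-dimensional $C^s$ submanifold, possibly empty;
\item $\dim_H Y\le\Delta(k)$.
\end{enumerate}
In particular, $k\le\dim_H(C_N\cap U)\le\max\{k,\Delta(k)\}$. If $F$ and $N$ are $C^\infty$, then the submanifold is $C^\infty$ and $\dim_HY\le k-1$.
\end{MTA}

The second theorem says that the cut locus has finite measure in its own dimension. Here $\HH^k$ is the Hausdorff measure of any auxiliary Riemannian metric.

\begin{MTB}
Let $U$ and $k$ be as in Theorem A, and suppose that $s>n-k+2$. Then $\HH^k(C_N\cap U)>0$, and every compact subset of $C_N\cap U$ has finite $\HH^k$ measure.
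\end{MTB}

For instance, a one-dimensional cut locus in a smooth compact manifold has finite length, whatever the dimension of the manifold. For $0<k<n-1$, Theorem B is, as far as we know, new already for $C^\infty$ Riemannian metrics.

The third theorem shows that every value allowed by Theorem A above $k-1$ occurs. The {\it singular set} of a cut locus consists of the points near which it is not a differentiable submanifold.

\begin{MTC}
Let $1\le k\le n-1$ and $k-1<D\le\Delta(k)$. There exist a point $q\in\Sph^n$ and a $C^s$ Riemannian metric on $\Sph^n$, conformal to the round metric and arbitrarily $C^s$-close to it, such that
\begin{enumerate}
\item the cut locus $C_q$ has topological dimension $k$ and Hausdorff dimension $\max\{k,D\}$;
\item the singular set of $C_q$ has Hausdorff dimension $D$.
\end{enumerate}
\end{MTC}

Theorems A and C, together with the round sphere, give a complete answer to the question about fractals.

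\begin{corollary}
For given $n$ and $s$, the Hausdorff dimensions of non-empty cut loci fill exactly the set
$$\{0\}\cup\bigcup_{k=1}^{n-1}\Bigl[k,\ \max\Bigl\{k,\ k-1+\frac{n-k+1}{s-1}\Bigr\}\Bigr].$$
They are all integers if and only if $s\ge n+1$. The same holds if only points of positively curved Riemannian spheres are considered.
\end{corollary}

\begin{remark}
By Theorem C, Theorem B fails for every $s<n-k+2$ when $k\ge1$. In the borderline case $s=n-k+2$ the Hausdorff dimension equals $k$, but we do not know whether the measure is locally finite, unless $k=n-1$. For $n=2$, Theorem C gives cut loci of infinite length for $C^{2,\alpha}$ metrics with any $\alpha<1$; a $C^{1,1}$ example is in \cite{I}. Thus the finiteness of the length, which is sometimes stated for $C^2$ metrics, requires more when differentiability is measured, as here, in a smooth atlas.
\end{remark}

We close the introduction with notation and standard facts (see \cite{BCS}, \cite{LN}, \cite{CR}; the usual proofs need only two continuous derivatives). Let $F^*$ be the dual norm of $F$, and $h:=\frac12(F^*)^2$. Off the zero section of $T^*M$, the function $h(x,p)$ is of class $C^s$ and $h_{pp}$ is positive definite. Let $\Phi_t$ be its Hamiltonian flow and $\Sigma$ the unit conormal bundle of $N$, a compact $C^{s-1}$ manifold of dimension $n-1$. For $w=(t,\theta)\in(0,\infty)\times\Sigma$ write
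$$\Phi_t(\theta)=(E(w),p(w)).$$
Thus $E$ is the normal exponential map of $N$. The map $(E,p)$ is a Lagrangian immersion of class $C^{s-1}$, and $p\cdot dE=dt$ by the Gauss lemma. The {\it multiplicity} of $w$ is $\dim\ker dE_w\le n-1$, and $w$ is {\it focal} if its multiplicity is positive.

We call $w$ {\it minimizing} if $d(N,E(w))=t$. This means that $t\le\tau(\theta)$, where the {\it cut time} $\tau:\Sigma\to(0,\infty]$ is continuous. The set of {\it cut vectors} is $K:=\{t=\tau(\theta)\}$, and $C_N=E(K)$ is closed. The map $E$ from the set of minimizing vectors onto $M\setminus N$ is proper, and it restricts to a diffeomorphism from $\{t<\tau\}$ onto $M\setminus(N\cup C_N)$. For $x\in C_N$, the set $\Gamma(x)$ of minimizing vectors over $x$ is a compact subset of $K$. It has at least two elements unless it contains a focal one.

The letters $C$ and $c$ stand for positive constants which may change from line to line.

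\section{The distance function near a cut vector}

We describe $E$ near a cut vector by a generating function. Such descriptions are classical (see \cite{B2}), and monotonicity properties like (3) below are used in \cite{CR}. We give the proofs because no derivative may be lost.

Fix $w_0\in K$ and a chart around $E(w_0)$, so that $x=E(w)$ and $p=p(w)$ are vectors in $\R^n$ for $w$ near $w_0$.

\begin{lemma}\label{gen}
For some $A>0$, the map $\xi:=Ax-p$ is a coordinate system on a neighborhood $W$ of $w_0$, and there is a $C^s$ function $S(\xi)$ on $W$ with the following properties, where $B:=\nabla^2S$.
\begin{enumerate}
\item $x=\nabla S(\xi)$. Hence the multiplicity equals $\dim\ker B$.
\item If $\xi_1\in W$ is minimizing, then $S(\xi)\ge S(\xi_1)+\nabla S(\xi_1)\cdot(\xi-\xi_1)$ on $W$. In particular $B(\xi_1)\ge0$.
\item In the coordinates $(t,\theta)$, the derivative $\partial_tB$ exists and is continuous, and $\partial_tB(w_0)$ is negative definite on $\ker B(w_0)$.
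\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. For $w=(t,\theta)$ near $w_0$ and $x'$ near $x$, add $\delta^{-1}(\sigma-t+\delta)(x'-x)$ to the geodesic $\sigma\mapsto E(\sigma,\theta)$ on $[t-\delta,t]$. We get a curve from $N$ to $x'$. Its length has uniformly bounded second derivatives in $x'$, and has gradient $p$ at $x'=x$ by the first variation formula. Hence, for all large $A$,
\begin{equation}\label{upper}
d(N,x')\le t+p\cdot(x'-x)+\tfrac A2|x'-x|^2 .
\end{equation}

Let $X$ and $P$ be the Jacobian matrices of $x$ and $p$ with respect to $(t,\theta)$. Since $(x,p)$ is a Lagrangian immersion, $(iX-P)^*(iX-P)=X^TX+P^TP>0$. So the polynomial $A\mapsto\det(AX-P)$ is not zero at $w_0$, and we can choose a large $A$ for which $\xi$ is a $C^{s-1}$ coordinate system. Put
$$S:=t+\xi\cdot x-\tfrac A2|x|^2 .$$
From $dt=p\cdot dx$ we get $dS=x\cdot d\xi$. This proves (1), and shows that $S$ is of class $C^s$ in $\xi$. If $\xi_1$ corresponds to $t_1$ and $x_1$, then
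$$S(\xi)-S(\xi_1)-x_1\cdot(\xi-\xi_1)=t+p\cdot(x_1-x)+\tfrac A2|x_1-x|^2-t_1 .$$
When $t_1=d(N,x_1)$, this is non-negative by \eqref{upper}, which proves (2).

Finally, $B=X\Xi^{-1}$ with $\Xi:=AX-P$. The pair $(X,P)$ solves the linearized Hamiltonian system, and in particular $\partial_tX=h_{px}X+h_{pp}P$. Therefore
$$\partial_tB=(h_{px}+Ah_{pp})B-h_{pp}-B(\partial_t\Xi)\Xi^{-1}.$$
This is continuous. Since $B$ is symmetric, its quadratic form on $\ker B$ is $-h_{pp}$.
\end{proof}

Suppose now that $w_0$ has multiplicity $\mu\ge1$, and put $r:=n-\mu\ge1$. Rotate the chart so that $\ker B(w_0)=\{0\}\times\R^\mu$, and write $x=(y,z)$ and $\xi=(\zeta,\eta)$ in $\R^r\times\R^\mu$.

\begin{lemma}\label{red}
The pair $(y,\eta)$ is a coordinate system on a neighborhood $V\times V'$ of $w_0$, where $V$ and $V'$ are balls. The function $T(y,\eta):=S-y\cdot\zeta$ is of class $C^s$ and has the following properties, where $G:=\partial_\eta^2T$.
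\begin{enumerate}
\item $z=\partial_\eta T$ and $\zeta=-\partial_yT$. Hence the multiplicity equals $\dim\ker G$.
\item If $(y,\eta_1)$ is minimizing, then $T(y,\eta)\ge T(y,\eta_1)+\partial_\eta T(y,\eta_1)\cdot(\eta-\eta_1)$ for all $\eta\in V'$.
\item In the coordinates $(t,\theta)$ we have $\partial_tG\le-c\,\mathrm{Id}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B$ in blocks $B_{ij}$. The block $B_{11}=\partial y/\partial\zeta$ is invertible at $w_0$, so $(y,\eta)$ is a $C^{s-1}$ coordinate system. We have $dT=-\zeta\cdot dy+z\cdot d\eta$, which gives the regularity and (1). Statement (2) is Lemma \ref{gen}(2) for two points with the same $y$. Since $G=B_{22}-B_{21}B_{11}^{-1}B_{12}$ and $B_{12}(w_0)=0$, we get $\partial_tG(w_0)=\partial_tB_{22}(w_0)<0$. Now (3) follows by continuity.
\end{proof}

\section{The cut locus is a submanifold at points of least multiplicity}

The next proposition is related to Warner's description of conjugate points of constant order (\cite{W}). We use minimality instead of third derivatives.

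\begin{proposition}\label{const}
Suppose that $w_0\in K$ has multiplicity $m\ge1$, and that all cut vectors near $w_0$ have multiplicity at least $m$. Then $w_0$ has an open neighborhood $K_0$ in $K$ such that $E(K_0)$ is a $C^s$ submanifold of dimension $n-1-m$ and $E:K_0\to E(K_0)$ is an open map.
\end{proposition}

\begin{proof}
We use Lemma \ref{red} with $\mu=m$. By assumption $G=0$ on $K$ near $w_0$. By Lemma \ref{red}(3) and the continuity of $\tau$, we may shrink $V\times V'$ so that $G$ is positive definite, zero or negative definite according as $t<\tau$, $t=\tau$ or $t>\tau$.

Suppose that $t>\tau$ at $(y,\eta)$ and $t\le\tau$ at $(y,\eta')$. On the segment from $\eta$ to $\eta'$ there is a first point $\eta''$ with $(y,\eta'')\in K$. The function $T(y,\cdot)$ is strictly concave between $\eta$ and $\eta''$. This contradicts Lemma \ref{red}(2) at $(y,\eta'')$. So the condition $t>\tau$ depends on $y$ only. Since $K$ is the boundary of $\{t>\tau\}$, there is a partition $V=V_+\cup V_0\cup V_-$ such that
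$$\{G>0\}=V_+\times V',\qquad K_0:=K\cap(V\times V')=V_0\times V',\qquad \{G<0\}=V_-\times V'.$$

Choose $\eta_0\ne\eta_1$ in $V'$ with midpoint $\eta_2$, and put
$$f(y):=T(y,\eta_0)+T(y,\eta_1)-2T(y,\eta_2).$$
Then $V_0=f^{-1}(0)$. Let $y\in V_0$. The function $T(y,\cdot)$ is affine, so the three vectors $(y,\eta_i)$ have the same image $x=(y,z(y))$. If $df_y=0$, then $\zeta_0+\zeta_1=2\zeta_2$. This gives $\xi_0+\xi_1=2\xi_2$, and hence $p_0+p_1=2p_2$ for three distinct unit covectors at $x$, contrary to strict convexity. Thus $V_0$ is a $C^s$ hypersurface in $V\subset\R^{n-m}$.

On $V_0$, the components of $z(y)$ are difference quotients of $T(y,\cdot)$ at fixed points of $V'$, so they are of class $C^s$. The set $E(K_0)$ is the graph of $z$ over $V_0$, and $E|_{K_0}$ corresponds to the projection $V_0\times V'\to V_0$.
\end{proof}

Let $U$ be an open set which meets $C_N$, and let $m$ be the least multiplicity of a cut vector over $U$. Let $Y_1$ be the set of $x\in C_N\cap U$ such that $\Gamma(x)$ contains a vector of multiplicity greater than $m$. If $m=0$, let $Y_2$ be the set of $x\in(C_N\cap U)\setminus Y_1$ such that $\Gamma(x)$ has at least three elements. If $m\ge1$, let $Y_2:=\emptyset$. Put
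\begin{equation}\label{YR}
Y:=Y_1\cup Y_2,\qquad R:=(C_N\cap U)\setminus Y.
\end{equation}

\begin{theorem}\label{reg}
The set $R$ is open in $C_N$ and is a $C^s$ submanifold of dimension $n-1-m$. Moreover $\dim_HY_2\le n-2$.
\end{theorem}

\begin{proof}
The set $Y_1$ is closed in $U$, by properness and the upper semicontinuity of the multiplicity. Let $x\in(C_N\cap U)\setminus Y_1$.

Suppose first that $m=0$. Then $\Gamma(x)=\{w_1,\dots,w_l\}$ with $l\ge2$. Let $u_i$ be the composition of $t$ with the local inverse of $E$ at $w_i$. Since $du_i=p$, the function $u_i$ is of class $C^s$. Near $x$ we have $d(N,\cdot)=\min_i u_i$, and the cut points are the points where the minimum is attained at least twice. The $du_i$ are distinct unit covectors, so no three of them are collinear. If $l=2$, then $C_N$ and $R$ agree near $x$ with the hypersurface $\{u_1=u_2\}$. In general, $Y_2$ is covered near $x$ by finitely many submanifolds $\{u_i=u_{i'}=u_{i''}\}$ of codimension two.

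Suppose next that $m\ge1$. By Proposition \ref{const}, each $w\in\Gamma(x)$ determines a germ $Z_w$ at $x$ of a submanifold of dimension $n-1-m$, namely the image of a small neighborhood of $w$ in $K$. By openness, $Z_w$ is locally constant in $w$. By properness, the germ of $C_N$ at $x$ is the union of these finitely many germs. It remains to show that $\Gamma(x)$ is connected.

If it is not, it is covered by two disjoint open subsets $O_1,O_2$ of $(0,\infty)\times\Sigma$, both of which meet it. Let $\mathcal B$ be a ball around $x$ so small that all minimizing vectors over $\mathcal B$ lie in $O_1\cup O_2$. The set $\mathcal B\setminus C_N$ is connected, because the germs $Z_w$ have codimension at least two. The continuous inverse of $E|_{\{t<\tau\}}$ maps it into $O_1\cup O_2$. The image meets both $O_1$ and $O_2$, as we see by shortening the vectors of $\Gamma(x)$ slightly. This is a contradiction.
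\end{proof}

\section{Key lemmas}

The two lemmas of this section follow Yomdin's method of approximating a map by semialgebraic maps at every scale (\cite{Y}, \cite{YC}). A family of semialgebraic sets has {\it bounded complexity} if the number and the degrees of the defining polynomials are bounded; for maps, this refers to their graphs. We use three facts, in which the constants depend only on these bounds and on the dimensions.
\begin{enumerate}
\item[(a)] A semialgebraic subset of a cube of side $\rho$ has at most $C$ components. Two points of a component are joined in it by a curve of length at most $C\rho$ (\cite{YC}, Chapter 4).
\item[(b)] If a semialgebraic subset of a ball of radius $\rho$ in $\R^k$ has dimension less than $k$, then for $\eps\le\rho$ its $\eps$-neighborhood has volume at most $C\eps\rho^{k-1}$ (\cite{YC}, Chapter 5).
\item[(c)] Let $P$ be a continuous semialgebraic map from a closed cube to $\R^k$. There is a semialgebraic set $Z_P\subset\R^k$, of dimension less than $k$ and bounded complexity, such that over each ball disjoint from $Z_P$ the map $P$ has a trivialization which respects all faces of the cube. The fiber may be empty.
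\end{enumerate}
Fact (c) is Hardt's theorem (\cite{BCR}, Theorem 9.3.2). One takes for $Z_P$ the union of the boundaries of the pieces of Hardt's partition. The uniform bound follows by treating the coefficients as additional variables.

The first lemma is due to Yomdin.

\begin{lemma}\label{yom}
Let $b>1$, let $Q$ be a cube of side $\rho\le1$, and let $f:Q\to\R^l$ have $C^b$ norm at most $\Lambda$. Then the image of $\{|df|\le\Lambda\rho^{b-1}\}$ is covered by $C$ balls of radius $\rho^b$, where $C$ depends only on $b$, $\Lambda$ and the dimensions.
\end{lemma}

\begin{proof}
A Taylor polynomial $P$ of $f$ satisfies $|f-P|\le C\rho^b$ and $|df-dP|\le C\rho^{b-1}$. The given set lies in the semialgebraic set $\{|dP|\le C\rho^{b-1}\}$. By (a), the latter has boundedly many components, and $P$ maps each of them to a set of diameter at most $C\rho^b$.
\end{proof}

The second lemma is a variant of the theorems of Vitushkin and Yomdin on the average number of components of the fibers of a smooth map (see \cite{YC}). We need it for maps which are only Lipschitz.

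\begin{lemma}\label{vit}
Let $I\subset\R^a$ be a closed cube, $1\le k\le a$ and $\kappa>a-k+1$. Let $f:I\to\R^k$ be Lipschitz. Suppose that for each cube $Q\subset I$, of side $\rho$, there is a continuous semialgebraic map $f_Q:Q\to\R^k$ with $|f-f_Q|\le C_0\rho^\kappa$, and that these maps have bounded complexity. Then the number $b(y)$ of components of $f^{-1}(y)$ is bounded by an integrable function of $y\in\R^k$.
\end{lemma}

\begin{proof}
We may assume that $I$ is the unit cube. Fix $y$. Put $\eps_j:=C_02^{-j\kappa}$ and
$$A_j:=\{\theta\in I\ |\ |f(\theta)-y|<4\eps_j\}.$$
Let $b_j(y)$ be the number of components of $A_j$ which meet $f^{-1}(y)$. A decreasing intersection of continua is a continuum. Hence points in different components of $f^{-1}(y)$ lie in different components of $A_j$ for large $j$, and $b\le\sup_jb_j$.

For a closed dyadic cube $Q$ of side $2^{-j}$, put $Q(\lambda):=\{\theta\in Q\ |\ |f_Q(\theta)-y|\le\lambda\eps_j\}$. With $\Lambda:=4\cdot2^\kappa+1$, and with $Q'$ another cube of the same side, we have
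\begin{equation}\label{incl}
f^{-1}(y)\cap Q\subset Q(2)\subset A_j,\quad A_{j-1}\cap Q\subset Q(\Lambda),\quad Q(\lambda)\cap Q'\subset Q'(\lambda+2).
\end{equation}
In particular $b_0\le C$ by (a), and $b_0$ vanishes outside $f(I)$.

Call $Q$ {\it good} if $f_Q$ is trivial, in the sense of (c), over the closed ball of radius $(\Lambda+2)\eps_j$ around $y$. Call it {\it bad} otherwise. By contracting the ball radially, we see that a good cube has two properties.
\begin{enumerate}
\item[(i)] A point of $Q(\Lambda)\cap Q'$ can be joined within this set to a point of $Q(0)$.
\item[(ii)] Two points of $Q(2)$ which can be joined in $Q(\Lambda+2)$ can be joined in $Q(2)$.
\end{enumerate}
Let $n_j(y)$ be the number of bad cubes of side $2^{-j}$. We claim that
\begin{equation}\label{rec}
b_j(y)\le b_{j-1}(y)+Cn_j(y)\qquad(j\ge1).
\end{equation}

Let $\theta,\theta^*\in f^{-1}(y)$ lie in the same component of $A_{j-1}$, but in different components of $A_j$. Since $A_{j-1}$ is open in $I$, there are points $\theta=\theta_0,\theta_1,\dots,\theta_l=\theta^*$ and dyadic cubes $Q_i$ of side $2^{-j}$ such that the segment $[\theta_{i-1},\theta_i]$ lies in $A_{j-1}\cap Q_i$. Put $\theta_0':=\theta$ and $\theta'_l:=\theta^*$.

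Suppose that $Q_1,\dots,Q_i$ are good. If $i<l$, use (i) to move $\theta_i$ within $Q_i(\Lambda)\cap Q_{i+1}$ to a point $\theta_i'\in Q_i(0)$. By \eqref{incl}, this path lies in $Q_{i+1}(\Lambda+2)$ and ends in $Q_{i+1}(2)$. Thus $\theta'_{i-1}$ and $\theta'_i$ belong to $Q_i(2)$ and are joined in $Q_i(\Lambda+2)$. By (ii) they are joined in $A_j$.

Since $\theta$ and $\theta^*$ are not joined in $A_j$, there is a first bad cube $Q_i$. The component of $\theta$ in $A_j$ contains $\theta'_{i-1}$, and hence a whole component of $Q_i(2)$. By (a), at most $Cn_j(y)$ components of $A_j$ have such a property. The other components counted by $b_j(y)$ lie in distinct components of $A_{j-1}$. This proves \eqref{rec}.

If $Q$ is bad for $y$, then $y$ is within $(\Lambda+2)\eps_j$ of both $Z_{f_Q}$ and $f_Q(Q)$. The set $f_Q(Q)$ has diameter at most $C2^{-j}$. By (b), these points $y$ form a set of volume at most $C\eps_j2^{-j(k-1)}$. There are $2^{ja}$ cubes, so
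$$\int n_j(y)\,dy\le C\,2^{-j(\kappa+k-1-a)}.$$
The right hand side is summable, and $b\le b_0+C\sum_jn_j$.
\end{proof}

\section{The proof of Theorem A}

\begin{proposition}\label{foc}
For $1\le\mu\le n-1$, the image under $E$ of the set of cut vectors of multiplicity $\mu$ has Hausdorff dimension at most $\Delta(n-\mu)$.
\end{proposition}

As $s\to\infty$ the bound tends to $n-1-\mu$. This is the value conjectured for smooth metrics in \cite{AG}, and proved there for $\mu\le2$.

\begin{proof}
Let $w_0$ be such a cut vector, and use Lemma \ref{red}, with $r=n-\mu$. It suffices to estimate $E(Z)$, where $Z$ is the set of cut vectors of multiplicity $\mu$ in a small neighborhood of $w_0$. Note that $G=0$ on $Z$. For small $\rho>0$ put
$$\eps:=\rho^{s-2},\qquad\delta:=\rho^{s-1}.$$
For $\delta\le\sigma\le\min\{\eps,\rho\}$, a {\it $\sigma$-box} is a product $J\times Q$ of a cube of side $\sigma$ in the variables $y$ and a cube of side $\rho$ in the variables $\eta$.

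We first show that $E(Z\cap(J\times Q))$ is covered by $C$ balls of radius $\sigma$. Fix $y_0\in J$. For $(y,\eta)\in Z\cap(J\times Q)$ we have
$$|\partial_\eta z(y_0,\eta)|=|G(y_0,\eta)-G(y,\eta)|\le C\sigma^{\min\{1,s-2\}}\le C\rho^{s-2}.$$
By Lemma \ref{yom} with $b=s-1$, the points $z(y_0,\eta)$ lie in $C$ balls of radius $\delta$. The assertion follows, since $|E(y,\eta)-E(y_0,\eta)|\le C\sigma$.

Next we show that $Z$ is covered by at most
\begin{equation}\label{count}
C\rho^{-\mu}\eps\,\sigma^{-r}
\end{equation}
$\sigma$-boxes.

Suppose that $s\le3$, so that $\eps\ge\rho$. For $(t,\theta),(t',\theta')\in Z$, Lemma \ref{red}(3) gives
$$c|t-t'|\le|G(t',\theta)|=|G(t',\theta)-G(t',\theta')|\le C|\theta-\theta'|^{s-2}.$$
So $Z$ is covered by $C\rho^{-(n-1)}\eps/\rho$ cubes of side $\rho$ in the coordinates $(t,\theta)$, and hence also in the coordinates $(y,\eta)$. Each cube is covered by $C(\rho/\sigma)^r$ boxes. This gives \eqref{count}.

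Suppose that $s>3$. At a point of $Z$, the difference between $T(y,\cdot)$ and its tangent affine function is non-negative and has no quadratic term. Hence it has no cubic term, that is, $\partial_\eta G=0$ on $Z$. Since $\partial_tG_{11}\ne0$, some derivative of $G_{11}$ with respect to $y$, say $\partial_{y_1}G_{11}$, is non-zero at $w_0$. Write $y=(y_1,y')$. Near $w_0$ the set $\{G_{11}=0\}$ is a graph $y_1=a(y',\eta)$ of class $C^{s-2}$. It contains $Z$, and $\partial_\eta a=0$ on $Z$.

Let $y'$ range over a cube of side $\sigma$ containing $y_0'$, and $\eta$ over a cube of side $\rho$. For the corresponding points of $Z$,
$$|\partial_\eta a(y_0',\eta)|\le C\sigma^{\min\{1,s-3\}}\le C\rho^{s-3},\qquad|y_1-a(y_0',\eta)|\le C\sigma .$$
By Lemma \ref{yom} with $b=s-2$, their coordinates $y_1$ lie in $C$ intervals of length $\eps$. So they are covered by $C\eps/\sigma$ boxes. There are $C\sigma^{-(r-1)}\rho^{-\mu}$ pairs of cubes, and \eqref{count} follows again.

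Thus $E(Z)$ is covered by $C\rho^{-\mu}\eps\sigma^{-r}$ balls of radius $\sigma$. The choice $\sigma=\delta$ gives $\dim_HE(Z)\le r-1+\frac{\mu+1}{s-1}$, and this number equals $\Delta(r)$ if $s\le3$. If $s>3$, we may also choose $\sigma=\eps$, which gives $\dim_HE(Z)\le r-1+\frac\mu{s-2}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $m$, $Y$ and $R$ be as in \eqref{YR}, and put $j:=n-1-m$. If $j=0$, then $Y$ is empty and $C_N\cap U$ is discrete by Theorem \ref{reg}. Assume that $j\ge1$. By Theorem \ref{reg}, Proposition \ref{foc} and the monotonicity of $\Delta$, the set $R$ is a $j$-dimensional submanifold and $\dim_HY\le\Delta(j)$.

The set $C_N\cap U$ contains a topological $j$-disc. For $m\ge1$ this follows from Proposition \ref{const}. For $m=0$ it holds because $E$ is a local diffeomorphism at some point of the topological hypersurface $K$ over $U$. Hence $k\ge j$. If $k=j$, the set $Y$ has the required properties.

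Suppose that $k>j$. The topological dimension does not exceed the Hausdorff dimension (\cite{HW}, Chapter VII). Hence $k\le\dim_H(C_N\cap U)\le\Delta(j)$. It follows that $k\le n-1$ and that $\Delta(j)<\Delta(k)$. In this case we replace $Y$ by the whole of $C_N\cap U$.

The last case forces $\Delta(k)>k$. Therefore
\begin{equation}\label{km}
k=n-1-m\qquad\text{whenever }s\ge n-k+2.
\end{equation}
For $C^\infty$ data, the sets \eqref{YR} do not depend on $s$, and we let $s\to\infty$.
\end{proof}

\section{The proof of Theorem B}

We may assume that $k\ge1$. By \eqref{km} we have $k=n-1-m$. Since $\Delta(k)<k$, the set $Y$ in \eqref{YR} has $\HH^k(Y)=0$, and the submanifold $R$ is not empty. Hence $\HH^k(C_N\cap U)>0$.

Put $e(\theta):=E(\tau(\theta),\theta)$, and let $w_0=(t_0,\theta_0)$ be a cut vector over $U$. By properness, it is enough to prove that
\begin{equation}\label{goal}
\HH^k(R\cap e(I))<\infty
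\end{equation}
for a small coordinate cube $I\subset\Sigma$ centered at $\theta_0$. We use the notation of Lemma \ref{gen}.

In general $\tau$ is not differentiable where the multiplicity jumps. When $m\ge1$, however, it can be approximated as well as a $C^{s-2}$ function can.

\begin{lemma}\label{appr}
If $m\ge1$ and $I$ is small, then $e$ is Lipschitz on $I$. Moreover, on each cube $Q\subset I$ of side $\rho$, it is within $C\rho^{s-2}$ of a continuous semialgebraic map of bounded complexity.
\end{lemma}

\begin{proof}
Here $s>m+3\ge4$. Let $\lambda(\cdot)$ denote the least eigenvalue of a symmetric matrix; it is a Lipschitz semialgebraic function. All cut vectors near $w_0$ are focal, so Lemma \ref{gen}(2) gives
$$\lambda(B(\tau(\theta),\theta))=0.$$

Let $\tilde B(t)$ be a path of symmetric matrices, with $\tilde B$ close to $B(w_0)$ and $\tilde B'$ close to $\partial_tB(w_0)$. A unit eigenvector $v$ for $\lambda(\tilde B(t))$ is close to $\ker B(w_0)$. By Lemma \ref{gen}(3), for $t'>t$,
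\begin{equation}\label{mono}
\lambda(\tilde B(t'))\le v\cdot\tilde B(t')v\le\lambda(\tilde B(t))-c(t'-t).
\end{equation}
Applied to $B(\cdot,\theta)$, this shows that $\tau$, and hence $e$, is Lipschitz near $\theta_0$.

Let $\theta_Q$ be the center of $Q$. Choose $C_1$, independent of $Q$, such that $|\tau-\tau(\theta_Q)|\le C_1\rho$ on $Q$. Let $B_Q$ and $E_Q$ be the Taylor polynomials of degree $\lceil s\rceil-3$ of $B$ and $E$ at $(\tau(\theta_Q),\theta_Q)$, in the variables $(t,\theta)$. On the set where $\theta\in Q$ and $|t-\tau(\theta_Q)|\le2C_1\rho$, they differ from $B$ and $E$ by at most $C\rho^{s-2}$, and \eqref{mono} applies to $B_Q(\cdot,\theta)$. So for each $\theta\in Q$, the equation $\lambda(B_Q(t,\theta))=0$ has exactly one solution $t=\tau_Q(\theta)$ in this set, and $|\tau_Q-\tau|\le C\rho^{s-2}$. The function $\tau_Q$ is continuous and semialgebraic of bounded complexity. The map $\theta\mapsto E_Q(\tau_Q(\theta),\theta)$ is the required approximation.
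\end{proof}

\begin{proof}[Proof of \eqref{goal} for $m\ge1$]
Let $\pi$ run over the coordinate projections $\R^n\to\R^k$. On any $k$-plane, the sum of their Jacobians is at least one. By the area formula,
$$\HH^k(R\cap e(I))\le\sum_\pi\int_{\R^k}\#\bigl(R\cap e(I)\cap\pi^{-1}(y)\bigr)\,dy.$$
Almost every $y$ lies outside $\pi(Y)$ and is a regular value of $\pi|_R$. For such $y$, the set $e(I)\cap\pi^{-1}(y)$ is countable, so $e$ is constant on each component of $(\pi\circ e)^{-1}(y)$. Hence the integrand is at most the number of these components. By Lemma \ref{appr}, we can apply Lemma \ref{vit} to $\pi\circ e$, with $a=n-1$ and $\kappa=s-2>n-k$. So the integrals are finite.
\end{proof}

The remaining case is essentially known (\cite{IT2}, \cite{LN}, \cite{CR}). The following short proof also works for $s=3$.

\begin{proof}[Proof of \eqref{goal} for $m=0$]
Let $x=e(\theta)\in R$ and $\Gamma(x)=\{w,w'\}$, with $w=(t,\theta)$. Let $p$ and $p'$ be the corresponding covectors, and put $\delta:=|p-p'|$. Then $\mathbf n:=(p-p')/\delta$ is the unit normal of $R$ in the chart. Since $\partial_tE(w)=h_p(x,p)$, the uniform convexity of $h(x,\cdot)$ gives
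$$0=h(x,p')-h(x,p)\ge-\delta\,\mathbf n\cdot\partial_tE+c\delta^2 .$$
So $\mathbf n\cdot\partial_tE\ge c\delta$. By the implicit function theorem, $e$ is continuously differentiable near $\theta$, and its Jacobian equals $|\det dE_w|/(\mathbf n\cdot\partial_tE)$.

We claim that $|\det dE_w|\le C\delta$. We may assume that $\delta$ is small. Then $w'=(t,\Phi_{-t}(x,p'))$ is close to $w$, so it lies in $W$ and has the coordinate $\xi+\delta\mathbf n$. Since $\nabla S(\xi+\delta\mathbf n)=\nabla S(\xi)$ and $B$ is Lipschitz, we get $|B(\xi)\mathbf n|\le C\delta$. This proves the claim. Hence the Jacobian of $e$ is bounded on $I\cap e^{-1}(R)$, and the area formula gives \eqref{goal}.
\end{proof}

\section{A fractal tree in the round sphere}

The idea of a tree whose branches lie in nested cones comes from \cite{IS}. To reach the optimal dimension, we pack the cones densely and choose the lengths of the edges at random.

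Put $\nu:=n-k+1\ge2$. Let $d_0$ be the round distance on $\Sph^\nu$, fix $o\in\Sph^\nu$, and put
$$\Omega:=\{d_0(o,\cdot)\le1\},\qquad\Omega':=\{\tfrac12\le d_0(o,\cdot)\le1\}.$$
An {\it edge} is a unit speed geodesic $\gamma:[0,\ell]\to\{d_0(o,\cdot)<\frac1{10}\}$, together with an {\it aperture} $\rho\in(0,\frac1{10})$. For $x\in\Omega\setminus\{\gamma(\sigma)\}$, let $\alpha(x,\sigma)$ be the angle at $\gamma(\sigma)$ between $\dot\gamma(\sigma)$ and the direction to $x$. By spherical trigonometry,
$$\partial_\sigma d_0(\gamma(\sigma),x)=-\cos\alpha,\qquad\partial_\sigma\alpha=\sin\alpha\,\cot d_0(\gamma(\sigma),x)\ge0 .$$
The {\it outer} and {\it inner cones} of the edge are the following subsets of $\Omega$, taken without their vertices:
$$O_\gamma:=\{\alpha(\cdot,0)\le2\rho\},\qquad I_\gamma:=\{\alpha(\cdot,\ell)\le\rho\}\subset\{\alpha(\cdot,0)\le\rho\}.$$

Fix a smooth function $\psi$ which equals $1$ on $(-\infty,1]$, equals $0$ on $[2,\infty)$, and decreases strictly in between. Define a decreasing homeomorphism $\varphi:[0,\ell]\to[\rho,2\rho]$ by $\sigma=\ell\psi(\varphi(\sigma)/\rho)$. On $\Omega$, put
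$$\hat v_\gamma(x):=\max_{0\le\sigma\le\ell}\Bigl\{-d_0(\gamma(\sigma),x)-\int_0^\sigma\cos\varphi\Bigr\},\qquad v_\gamma:=\hat v_\gamma+d_0(\gamma(0),\cdot).$$
Adding $v_\gamma$ turns a spherical wave which converges to $\gamma(0)$ into a wave which converges to the whole edge.

\begin{lemma}\label{edge}
The Lipschitz functions $v_\gamma$ and $\hat v_\gamma$ have the following properties.
\begin{enumerate}
\item $v_\gamma=0$ outside $O_\gamma$, and $\hat v_\gamma+d_0(\gamma(\ell),\cdot)$ is constant on $I_\gamma$.
\item Off the edge, $\hat v_\gamma$ is smooth and $|\nabla\hat v_\gamma|=1$.
\item $\hat v_\gamma$ decreases with unit speed along each geodesic which leaves $\gamma(\sigma)$ at the angle $\varphi(\sigma)$ with $\dot\gamma(\sigma)$. After its initial point, such a geodesic lies in $O_\gamma\cap\{\alpha(\cdot,\ell)\ge\rho\}$.
\item On $\Omega'$ we have $|\nabla^iv_\gamma|\le C_i\ell\rho^{2-i}$ for all $i\ge0$, with $C_i$ independent of the edge.
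\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be off the edge. The derivative in $\sigma$ of the expression to be maximized is $\cos\alpha-\cos\varphi$, and $\alpha-\varphi$ is strictly increasing. So there is a unique maximum point $\sigma(x)$. It is $0$ if $\alpha(x,0)\ge2\rho$, it is $\ell$ if $\alpha(x,\ell)\le\rho$, and otherwise it is determined by $\alpha=\varphi$. In all three cases it solves
\begin{equation}\label{sig}
\sigma-\ell\,\psi(\alpha(x,\sigma)/\rho)=0.
\end{equation}
The left hand side is smooth, because $\psi(\alpha/\rho)$ is constant near $\alpha=0$ and $\alpha=\pi$. Its derivative in $\sigma$ is at least one. Hence $\sigma(x)$ is smooth. Since the maximum point is unique, $\nabla\hat v_\gamma(x)$ is the gradient of $-d_0(\gamma(\sigma),\cdot)$ at $x$, with $\sigma=\sigma(x)$ held fixed. This proves (1) and (2). On a geodesic as in (3), $\sigma(x)$ is constant. Together with the monotonicity of $\alpha$, this gives (3).

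For (4), note first that $0\le v_\gamma\le\ell(1-\cos2\rho)\le2\ell\rho^2$. The function $a:=1-\cos\alpha$ has uniformly bounded derivatives at a fixed distance from the edge. For every $\sigma$ it vanishes, together with its gradient in $x$, on the forward prolongation of the edge. Each point of $O_\gamma\cap\Omega'$ is within $2\rho$ of this prolongation. Therefore
$$|\partial_\sigma^l\nabla^ia|\le C_{i,l}\,\rho^{2-i}\qquad\text{on }(O_\gamma\cap\Omega')\times[0,\ell].$$
We can write $\psi(\alpha/\rho)=\Psi_\rho(a/\rho^2)$, where the derivatives of $\Psi_\rho$ are bounded independently of $\rho$. Differentiating \eqref{sig} repeatedly, we obtain $|\nabla^i\sigma|\le C_i\ell\rho^{-i}$. Now (4) for $i\ge1$ follows from the formula
$$\nabla v_\gamma(x)=-\int_0^{\sigma(x)}\nabla a(x,\sigma)\,d\sigma.\qedhere$$
\end{proof}

Fix $\beta\in(0,\nu-1]$ and small numbers $\lambda,\eps\in(0,\frac1{10})$. Put
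\begin{equation}\label{par}
\rho_j:=\frac{\lambda^j}{j!},\qquad\ell_j:=\eps\,4^{-j}\rho_j^{s-2},\qquad m_j:=\bigl\lfloor c_0(j/\lambda)^\beta\bigr\rfloor .
\end{equation}
Note that $\rho_{j-1}/\rho_j=j/\lambda$. We choose $c_0$, and then $\lambda$, so small that for all $j\ge2$ we have $m_j\ge2$, and an open cap of radius $\rho_{j-1}$ in $\Sph^{\nu-1}$ contains $m_j$ disjoint closed caps of radius $3\rho_j$.

The edges of generation $j$ will have aperture $\rho_j$ and lengths in $[\ell_j,2\ell_j]$. The first generation is a single edge starting at $o$. At the end of each edge of generation $j-1$, take the cap of radius $\rho_{j-1}$ around its final direction, and attach $m_j$ edges pointing to the centers of the small caps. We fix these directions with respect to an orthonormal frame, which is parallel along each edge and is turned by a fixed matrix at each vertex.

The outer cones of the children of an edge $\gamma$ are disjoint, and they lie in the part $\{\alpha(\cdot,\ell)<\rho\}$ of $I_\gamma$. Hence all outer cones of one generation are disjoint. Let $\TT_j$ be the union of the edges of generation at most $j$, and let $X$ be the set of limits of infinite chains of edges. The closure of $\bigcup_j\TT_j$ is $\TT:=X\cup\bigcup_j\TT_j$.

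\begin{lemma}\label{dimX}
The set $X$ is a Cantor set. For a suitable choice of the lengths,
$$\dim_HX=\omega:=\min\Bigl\{\frac\beta{s-2},\ \frac{\beta+1}{s-1}\Bigr\}.$$
\end{lemma}

\begin{proof}
The limit $x$ of a chain through an edge $\gamma$ of generation $j$ lies in the closure of $I_\gamma$. Hence
\begin{equation}\label{loc}
\alpha(x,0)\le\rho_j,\qquad\ell_j/2\le d_0(\gamma(0),x)\le3\ell_j .
\end{equation}
So if two chains differ for the first time in generation $j$, their limits satisfy
\begin{equation}\label{sep}
d_0(x,x')\ge c\,\ell_j\rho_j .
\end{equation}
Thus $X$ is homeomorphic to the space of chains, which is a Cantor set.

Because of the factorial in \eqref{par}, we have $\rho_{j-1}=\rho_j^{1+o(1)}$ and $\ell_j=\rho_j^{s-2+o(1)}$, and the number of edges of generation $j$ is $N_j=\rho_j^{-\beta+o(1)}$. By \eqref{loc}, $X$ is covered by $N_j$ balls of radius $3\ell_j$, and also by $CN_j/\rho_j$ balls of radius $\ell_j\rho_j$. Hence $\dim_HX\le\omega$.

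For the lower bound, choose the lengths independently, with uniform distribution in $[\ell_j,2\ell_j]$. Consider two chains as in \eqref{sep}. Vary only the length of the $j$-th edge of the first chain. Then $x'$ stays fixed, while $x$ is moved by the rotations which slide this edge along its great circle. So $x$ runs through a short arc of a circle of radius at least $\frac12$, with speed at least $\frac12$. Therefore the probability that $d_0(x,x')\le t$ is at most $Ct/\ell_j$.

Let $0<\vartheta<\omega$ and $\vartheta\ne1$. By \eqref{sep}, the expectation of $d_0(x,x')^{-\vartheta}$ is at most
$$C\int_{c\ell_j\rho_j}^\infty t^{-\vartheta-1}\min\{1,t/\ell_j\}\,dt\le C\ell_j^{-\vartheta}\bigl(1+\rho_j^{1-\vartheta}\bigr).$$
Give the space of chains the uniform product measure. The pairs which differ for the first time in generation $j$ have measure at most $1/N_{j-1}$. So the expected $\vartheta$-energy of the induced measure on $X$ is at most
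$$C\sum_j\Bigl(\rho_j^{\beta-(s-2)\vartheta+o(1)}+\rho_j^{\beta+1-(s-1)\vartheta+o(1)}\Bigr)<\infty.$$
A set which carries a probability measure of finite $\vartheta$-energy has Hausdorff dimension at least $\vartheta$ (\cite{F}, Theorem 4.13). Letting $\vartheta$ tend to $\omega$ along a sequence, we get $\dim_HX\ge\omega$ almost surely.
\end{proof}

\section{The proof of Theorem C}

As $\beta$ runs over $(0,n-k]$, the number $k-1+\omega$ runs over $(k-1,\Delta(k)]$. We choose $\beta$ so that $k-1+\omega=D$, and take the tree $\TT$ of Lemma \ref{dimX}.

As in \cite{GS}, we deflect the geodesics by changing the metric in a band. Deflecting them towards the whole tree in one step would cost a derivative in our conformal construction. We therefore give each generation a band of its own, in which the incoming wave is exactly spherical on the relevant cones.

Let $q$ be the antipode of $o$, and $u_0:=d_0(q,\cdot)=\pi-d_0(o,\cdot)$. Choose smooth functions $\chi_j:\Sph^\nu\to[0,1]$ with $|\nabla^i\chi_j|\le C_i2^{ij}$, such that $\chi_j=1$ where $d_0(o,\cdot)\le\frac12+2^{-j-2}$ and $\chi_j=0$ where $d_0(o,\cdot)\ge\frac12+2^{-j-1}$. Thus $\chi_j=1$ on the support of $\chi_{j+1}$. For $j\ge1$ define
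$$u_j:=u_{j-1}+\chi_j\sum_\gamma v_\gamma,\qquad f_j:=|\nabla u_j|^2-|\nabla u_{j-1}|^2,$$
where the sum is over the edges of generation $j$. The function $u_j$ is Lipschitz, and it is smooth off $\{q\}\cup\TT_j$.

\begin{lemma}\label{lens}
The function $f_j$ extends to a smooth function on $\Sph^\nu$ supported in $\Omega'$, and $\|f_j\|_{C^s}\le C\eps2^{-j}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an edge of generation $j$. By Lemma \ref{edge}(1) and induction, $u_{j-1}+d_0(\gamma(0),\cdot)$ is constant on $O_\gamma\cap\operatorname{supp}\chi_j$. On this set, off the edge, both $u_{j-1}$ and $u_{j-1}+v_\gamma$ have unit gradient. So $2\nabla u_{j-1}\cdot\nabla v_\gamma=-|\nabla v_\gamma|^2$, and
$$f_j=2v_\gamma\nabla u_{j-1}\cdot\nabla\chi_j-\chi_j|\nabla v_\gamma|^2+|\nabla(\chi_jv_\gamma)|^2 .$$
This vanishes where $\chi_j=1$. Outside these disjoint sets we have $f_j=0$. This proves the first assertion.

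By Lemma \ref{edge}(4) and $2^j\le1/\rho_j$, we get $|\nabla^if_j|\le C_i2^j\ell_j\rho_j^{2-i}$ for all $i$. Interpolation between $i=\lceil s\rceil-1$ and $i=\lceil s\rceil$ gives $\|f_j\|_{C^s}\le C2^j\ell_j\rho_j^{2-s}=C\eps2^{-j}$.
\end{proof}

We now pass to dimension $n$. Regard $\Sph^n$ as a subset of $\R^\nu\times\R^k$, and define
$$\Pi:\Sph^n\to\Sph^\nu,\qquad\Pi(x,y):=(x,|y|).$$
The image is a closed hemisphere. Over its interior, $\Pi$ is a Riemannian submersion and a trivial bundle with fiber $\Sph^{k-1}$. Place $o$ on the boundary of the hemisphere, and let the first edge start along the inner normal. Then all outer cones lie in the open hemisphere. We identify $q$ with its unique preimage, and put $\tilde u_j:=u_j\circ\Pi$, $\tilde\TT_j:=\Pi^{-1}(\TT_j)$ and $\tilde\TT:=\Pi^{-1}(\TT)$.

Let $g_0$ be the round metric of $\Sph^n$. For small $\eps$, put
$$g_j:=\Bigl(1+\sum_{i=1}^jf_i\circ\Pi\Bigr)g_0,\qquad g:=\lim_{j\to\infty}g_j .$$
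The supports of the $f_i$ lie in one compact subset of the open hemisphere. By Lemma \ref{lens}, the metrics $g_j$ are smooth and converge in the $C^s$ norm, and $\|g-g_0\|_{C^s}\le C\eps$. In particular, for an integer $s$, the metric $g$ has $s$ continuous derivatives. By construction, $\tilde u_j$ is smooth off $\{q\}\cup\tilde\TT_j$, and it has unit gradient there with respect to $g_j$.

\begin{proposition}
The cut locus of $q$ in $(\Sph^n,g)$ is $\tilde\TT$.
\end{proposition}

\begin{proof}
We first show that $\tilde u_j=d_{g_j}(q,\cdot)$. The function $\tilde u_j$ is Lipschitz, has unit gradient almost everywhere and vanishes at $q$. So $\tilde u_j\le d_{g_j}(q,\cdot)$.

From every point other than $q$ there starts a curve along which $\tilde u_j$ decreases with unit speed. Off $\tilde\TT_j$, we follow the gradient backwards. At a point over an edge of generation $i\le j$, we take a horizontal lift of a short geodesic given by Lemma \ref{edge}(3). Near the tree the metric is round and all cut-off functions equal one. The geodesic avoids the outer cones of all later generations, so $u_j=u_i=\hat v_\gamma+\mathrm{const}$ along it, as required.

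It follows that, for every $\kappa\in(0,1)$, the function $\tilde u_j-\kappa\,d_{g_j}(q,\cdot)$ can attain its minimum only at $q$. Hence $\tilde u_j=d_{g_j}(q,\cdot)$. Consequently $\tilde u_j$ converges uniformly to $d_g(q,\cdot)$.

Lemma \ref{edge}(3) provides at least two different directions at each point of $\tilde\TT_i$, and $d_g(q,\cdot)=\tilde u_i$ along the corresponding geodesics. So each such point is reached by two minimal geodesics from $q$. Since the cut locus is closed, it contains $\tilde\TT$.

Conversely, let $x\notin\tilde\TT\cup\{q\}$. The gradient line of $\tilde u_j$ from $x$ exists for a time $\delta>0$ independent of $j$. Its endpoint $x_j$ satisfies $d_{g_j}(q,x_j)=d_{g_j}(q,x)+\delta$ and $d_{g_j}(x,x_j)=\delta$. A limit point of the sequence $\{x_j\}$ satisfies the same equations for $g$. So $x$ is an interior point of a minimal geodesic from $q$, and it is not a cut point.
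\end{proof}

\begin{proof}[End of the proof of Theorem C]
The set $\tilde\TT$ is a countable union of compact sets, namely the preimages of the edges and the set $\Pi^{-1}(X)$. The former have topological and Hausdorff dimension $k$. The latter is bi-Lipschitz equivalent to $X\times\Sph^{k-1}$, so it has topological dimension $k-1$ and Hausdorff dimension $k-1+\omega=D$. By the sum theorem (\cite{HW}, Chapter III), $\tilde\TT$ has topological dimension $k$. Its Hausdorff dimension is $\max\{k,D\}$.

By the nesting of the cones, $\TT$ coincides with an edge near each interior point of that edge. So the singular set lies over $X$ and the countably many vertices, and it has Hausdorff dimension at most $D$. At each vertex other than $o$, two edges start in linearly independent directions, so all points over the vertex are singular. These vertices accumulate at every point of $X$, and the singular set is closed. Hence it contains $\Pi^{-1}(X)$, and its Hausdorff dimension is $D$.
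\end{proof}

\end{document}
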